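\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cW}{{\mathcal W}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Critical wave maps on nontrapping space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from a $(1+3)$-dimensional space-time into a compact
manifold. The metric is an arbitrarily large, time dependent perturbation of
the Minkowski metric inside a cylinder. If linear waves obey localized energy
estimates, as they do for every nontrapping product metric, then smooth data
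which are small in $\dot H^{3/2}\times\dot H^{1/2}$ give global smooth
solutions which scatter.
\end{abstract}

\maketitle

\section{Introduction}

This article proves global regularity for wave maps with small critical
Sobolev norm on three dimensional backgrounds which may be far from flat. No
symmetry is assumed, and the target is any compact Riemannian manifold. The
one global property of the background that enters is local energy decay for
the linear wave equation.

Let $\cN\subset\R^d$ be a compact submanifold without boundary, and let $g$ be
a Lorentzian metric on $[0,\infty)\times\R^n$. A wave map is an $\cN$-valued
solution of
\begin{equation}\label{wm}
\Box_g u\perp T_u\cN,\qquad u(0)=u_0,\quad \p_tu(0)=u_1\in T_{u_0}\cN .
\end{equation}
The scale invariant space for the data is $\dot H^{n/2}\times\dot H^{n/2-1}$.

For the Minkowski metric, global regularity for small data in this space is
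due to Tao \cite{Tao} when $\cN$ is a sphere, following Tataru's result
\cite{Tat01} in the critical Besov space. Other targets were treated by, among
others, Shatah and Struwe \cite{ShSt} for $n\ge4$, Krieger \cite{Kr} for
$n=3$, and Tataru \cite{Tat05} for $n\ge 2$. When $n\ge4$, a change of gauge
and Strichartz estimates with time exponent $2$ suffice. When $n=3$, the
$L^2L^\infty$ Strichartz estimate is false \cite{KM}. The proofs then use null
frame spaces, which are built from the symmetries of Minkowski space.

On curved backgrounds, local well-posedness above the critical exponent was
proved by Geba for $3\le n\le5$ and by Gavrus, Jao and Tataru for $n=2$; see
\cite{GJT} for both. At the critical exponent, Lawrie \cite{Law} obtained
global solutions on $\R\times\R^4$ when the spatial metric is a small
perturbation of the Euclidean one. He notes that the forbidden endpoint
excludes $n=3$ from his argument. Hyperbolic spaces of dimension at least four
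are treated in \cite{LOS}, and equivariant maps on rotationally symmetric
manifolds in \cite{DZ}. We know of no global result at the critical exponent,
in any dimension, for large perturbations of Minkowski space without symmetry.

For Strichartz estimates there is a well established way to reach large
perturbations: short time estimates near the perturbation are glued to global
estimates near infinity by means of local energy decay. See Smith and Sogge
\cite{SmSo}, Burq \cite{Burq}, and Metcalfe and Tataru \cite{MT}. We shall
find a substitute for the $L^2L^\infty$ estimate which survives this gluing,
and a gauge in which this substitute and the $L^4$ Strichartz estimate close
the nonlinear problem. No null form estimate is needed.

We turn to the precise statements. From now on $n=3$, $\nabla=\nabla_x$,
$\p=(\p_t,\nabla)$, $\Box=-\p_t^2+\Delta$, and $B_r=\{|x|\le r\}$. We assume
that
\begin{equation}\label{metric}
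\begin{gathered}
g_{\alpha\beta},\ g^{\alpha\beta}\text{ are bounded with all their
derivatives},\qquad g^{00}\le-c<0,\\
g\text{ is the Minkowski metric for }|x|\ge R_0 .
\end{gathered}
\end{equation}
We normalize the wave operator as
\[
P=|g^{00}|^{-1}\Box_g=a^{\alpha\beta}\p_\alpha\p_\beta+b^\alpha\p_\alpha,
\qquad a^{00}=-1 .
\]
Let $c_0$ bound the speed of propagation, and put $R=R_0+3+2c_0$. For a time
interval $I$, the space $LE(I)$ consists of those $v$ with
$(v,\p_tv)\in C(I;\dot H^1\times L^2)$ for which $Pv$ is supported in
$I\times B_R$ and
\[
\|v\|_{LE(I)}=\|\p v\|_{L^\infty L^2}+\|(v,\p v)\|_{L^2(I\times B_{R+4})}
+\|Pv\|_{L^2}<\infty .
\]
Here $\dot H^1\subset L^6$. A \emph{$p$-atom} is a finite sum
$\Phi=\sum_j1_{I_j}(t)\,\p w_j$ with disjoint intervals $I_j$ and
$\sum_j\|w_j\|^p_{LE(I_j)}\le1$. Our substitute for the $L^2L^\infty$ norm is
\[
\|W\|_K=\sup\bigl\{\||W||\Phi|\|_{L^2}:\ \Phi\text{ is a $4$-atom}\bigr\}.
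\]
It measures how well $W$ serves as the weight in a localized energy estimate.
Directly from the definition,
\begin{equation}\label{Kprop}
\|W\|_K\le\|W\|_{L^2L^\infty},\qquad
\Bigl\|\Bigl(\sum|W_i|^2\Bigr)^{1/2}\Bigr\|_K^2\le\sum\|W_i\|_K^2 .
\end{equation}

Fix a radial $\vartheta\in C_0^\infty(|\xi|<2)$ which equals $1$ for
$|\xi|\le1$. Set $S_{\le\sigma}=\vartheta(D_x/\sigma)$ and
$S_\la=S_{\le\la}-S_{\le\la/2}$. The letters $\kappa,\la,\mu,\nu$ denote
elements of $2^{\mathbb Z}$, and $k_\mu(x)=\mu^3k(\mu x)$. Our first result is
a global bilinear estimate with no logarithmic loss.

\begin{theorem}\label{tbil}
Assume \eqref{metric}, and let $k$ be a Schwartz function on $\R^3$. For all
$I$ and $\mu$,
\begin{align}
\|S_\mu\p v\|_{L^4(I\times\R^3)}&\lesssim\mu^{1/2}\|v\|_{LE(I)},\label{L4}\\
\|1_I\,k_\mu*\p v\|_K&\le C(k)\,\mu\,\|v\|_{LE(I)},\label{bil}
\end{align}
where $C(k)$ is a Schwartz seminorm of $k$.
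\end{theorem}

To apply this we need to know that linear waves belong to $LE$.

\begin{definition}
The metric $g$ has \emph{local energy decay} if the following holds for
$j=0,1$ and each $\rho\ge R_0$. Whenever $Pv$ is supported in
$[0,\infty)\times B_\rho$,
\begin{equation}\label{led}
\|\p v\|_{L^\infty H^j}+\|(v,\p v)\|_{L^2H^j(B_\rho)}
\lesssim_\rho\|\p v(0)\|_{H^j}+\|Pv\|_{L^2H^j}.
\end{equation}
\end{definition}

Our main result is the following.

\begin{theorem}\label{tmain}
Let $g$ satisfy \eqref{metric} and have local energy decay. There is an
$\e_0=\e_0(g,\cN)>0$ with the following property. Let $(u_0,u_1)$ be smooth
and equal to $(q,0)$ outside some compact set, where $q\in\cN$. If
\[
\|u_0\|_{\dot H^{3/2}}+\|u_1\|_{\dot H^{1/2}}\le\e_0,
\]
then \eqref{wm} has a unique global smooth solution, and
\begin{equation}\label{mainbd}
\|\p u\|_{L^\infty\dot H^{1/2}}+\|\p u\|_{L^4}
\lesssim\|\p u(0)\|_{\dot H^{1/2}} .
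\end{equation}
Moreover there are an orthonormal frame $e$ of $u^*T\cN$ and a solution $v_+$
of $\Box v_+=0$ such that
\[
\lim_{t\to\infty}\|e^T\p u(t)-\p v_+(t)\|_{\dot H^{1/2}}=0 .
\]
\end{theorem}

The constants do not depend on the support of the data, on their energy, or on
any higher norm. The classical decay theory for nontrapping metrics gives an
unconditional statement.

\begin{corollary}\label{cor}
Let $\gamma$ be a smooth Riemannian metric on $\R^3$ which is Euclidean
outside a compact set, and suppose that every geodesic leaves every compact
set. Then the conclusions of Theorem \ref{tmain} hold for $g=-dt^2+\gamma$.
They also hold for every $g$ satisfying \eqref{metric} which equals
$-dt^2+\gamma$ for large $t$.
\end{corollary}

Exact flatness near infinity is used through Huygens' principle, and we do not
treat long range metrics. As in \cite{Tao}, the result concerns smooth
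solutions. Continuity of the flow map in the critical space is not discussed.

Section 2 contains the proof of Theorem \ref{tbil}. In Section 3 we deduce
Theorem \ref{tmain} and Corollary \ref{cor}.

\section{The bilinear estimates}

We use the atomic spaces $U^p$ of Hilbert space valued functions. Their atoms
are the step functions $\sum1_{I_j}f_j$ with $\sum\|f_j\|^p\le1$. The first
two facts below follow from \cite[Corollary 2.6, Theorem 2.8, Proposition
2.10]{HHK}. The third follows from the definition by taking products of convex
combinations.
\begin{enumerate}
\item[(U1)] If $Z$ is continuous, $\sup\|Z\|\le1$, and
$\sum\|Z(t_{j+1})-Z(t_j)\|^2\le1$ for all increasing sequences $t_j$, then
$\|Z\|_{U^4}\lesssim1$.
\item[(U2)] If $F\in L^1$, then
$\|\int_{t_0}^tF\|_{U^2}\lesssim\sup|\int\langle F,Z\rangle\,dt|$, where $Z$
runs over the $U^4$ atoms.
\item[(U3)] $\|\sum1_{I_j}Z_j\|_{U^p}^p\le\sum\|Z_j\|^p_{U^p}$ for disjoint
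intervals $I_j$.
\end{enumerate}

\subsection{Analysis on short time intervals}

The characteristic roots of $P$ are $h(t,x,\xi)$ and $-h(t,x,-\xi)$, where
\[
h=a^{0j}\xi_j+\bigl((a^{ij}+a^{0i}a^{0j})\xi_i\xi_j\bigr)^{1/2}.
\]
The quadratic form here is uniformly positive definite. Let $H(t)$ be the Weyl
quantization of $(1-\vartheta(\xi))h$, and let $E(t,t')$ be the unitary
propagator of $D_t-H(t)$. We write $E(t)=E(t,0)$. By the \emph{flat case} we
mean $P=\Box$ and $H=|D_x|$.

We recall the Lax parametrix \cite[Chapter 10]{Ku}. There are
$\delta_0,\mu_0>0$ such that, for $\tau=t-t'$ with $|\tau|\le\delta_0$,
\begin{equation}\label{lax}
E(t,t')f(x)=(2\pi)^{-3}\int e^{ix\xi+i\tau\tilde h(t,t',x,\xi)}
p(t,t',x,\xi)\hat f(\xi)\,d\xi .
\end{equation}
Here $\tilde h=h+O_{S^1}(\tau)$ is homogeneous of degree one for
$|\xi|\ge\mu_0/8$, and $p=1+O_{S^0}(\tau)$. Operators with this phase and an
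amplitude in $S^0$ are bounded on $L^2$. If $c\in S^0$, then $c(x,D)E(t,t')$
has the same phase and the amplitude
\begin{equation}\label{comp}
c(x,\xi)+O_{S^0}(\tau)+O_{S^{-1}}(1).
\end{equation}
We take $\delta_0$ so small that $\p_\xi^2\tilde h$ is uniformly positive
definite transversally to $\xi$, at the scale of $|\xi|$.

\begin{lemma}\label{lhalf}
Let $M=m(D_x/\mu)$, with $m$ smooth and supported in $\frac14\le|\xi|\le4$.
Let $|J|\le\delta_0$ and $\mu\ge\mu_0$. Let $\phi=\sum1_{I_j}E(t)f_j$, with
disjoint intervals $I_j\subset J$ and $\sum\|f_j\|_{L^2}^4\le1$. Then on
$J\times\R^3$
\[
\|ME(t)f\|_{L^4}\lesssim\mu^{1/2}\|f\|_{L^2},\qquad
\|\phi\cdot ME(t)f\|_{L^2}\lesssim\mu\|f\|_{L^2}.
\]
The constants are bounded by a $C^N$ norm of $m$. In the flat case $J$ and
$\mu$ may be arbitrary.
\end{lemma}

For two free waves in the flat case the second bound is classical; see
\cite{FK}. The idea of allowing a rougher atomic structure for the high
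frequency factor is due to Candy and Herr \cite{Ca,CH}, who developed it for
transverse waves with constant coefficients.

\begin{proof}
Let $K_1(t,x;t',y)$ be the kernel of $ME(t,t')M^*$. Stationary phase gives the
usual dispersive bound
\begin{equation}\label{disp}
|K_1|\lesssim\mu^3(1+\mu|\tau|)^{-1}.
\end{equation}
The $L^4$ estimate follows by $TT^*$ and the Hardy--Littlewood--Sobolev
inequality.

\emph{Step 1: two waves.} We claim that
\begin{equation}\label{two}
\|ME(t)f\cdot E(t)f'\|_{L^2}\lesssim\mu\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}
For $S_{\le64\mu}E(t)f'$ this follows by summing the $L^4$ estimates. (In the
curved case, Bernstein's inequality handles the frequencies below $\mu_0$.)
Put $Q=1-S_{\le64\mu}$, and define $T(t):L^2\otimes L^2\to L^2$ by
\[
T(t)(f\otimes f')=ME(t)f\cdot QE(t)f' .
\]
The kernel of $T(t)T(t')^*$ is $K_1K_2$, where $K_2$ is the kernel of
$QE(t,t')Q$. By \eqref{comp}, $K_1$ and $K_2$ have the phase of \eqref{lax}
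and the amplitudes
\[
p_1=|m(\xi/\mu)|^2+O_{S^0}(|\tau|+\mu^{-1}),\quad
p_2=(1-\vartheta(\xi/64\mu))^2+O_{S^0}(|\tau|+\mu^{-1}).
\]
These are supported in $\mu/4\le|\xi|\le4\mu$ and $|\xi|\ge64\mu$
respectively. We take the sum of the two frequencies as a new variable $\xi$.
Then $K_1K_2$ also has the phase of \eqref{lax}, with the amplitude
\[
p_3(x,\xi)=\frac{\mu^3}{(2\pi)^3}\int e^{i\mu\tau\Theta}
p_1(x,\mu\eta)\,p_2(x,\xi-\mu\eta)\,d\eta,
\]
where
\[
\Theta=\mu^{-1}\bigl(\tilde h(\mu\eta)+\tilde h(\xi-\mu\eta)
-\tilde h(\xi)\bigr).
\]
On the support, $|\eta|\approx1$ and $|\xi|\ge60\mu$. There $\Theta$ and the
amplitudes are bounded under repeated application of $\p_\eta$, $\p_x$ and
$|\xi|\p_\xi$.

By strict convexity, $|\nabla_\eta\Theta|\gtrsim\angle(\eta,\xi)$. By
homogeneity, $\Theta$ and $\nabla_\eta\Theta$ both vanish on the ray
$\eta\in\R_+\xi$. The Hessian in the two directions transverse to this ray is
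uniformly positive definite. We integrate by parts away from the ray. Near it
we apply stationary phase in the two transverse variables. The critical value
is identically zero, so the expansion holds in $S^0$. For a positive definite
$2\times2$ matrix $B$,
\[
\int_{\R^2}e^{i\Lambda By\cdot y/2}\,dy=\frac{2\pi i}{\Lambda\sqrt{\det B}}
\qquad\text{for both signs of }\Lambda .
\]
Hence, for $\mu|\tau|\ge1$,
\[
p_3=\frac{\mu^2}{\tau}\Bigl(c(t,x,\xi)+O_{S^0}(|\tau|+\mu^{-1})\Bigr)
+O_{S^0}\bigl(\mu^3(\mu\tau)^{-2}\bigr).
\]
The symbol $c\in S^0$ is computed from $h(t,x,\cdot)$ and the leading terms of
$p_1,p_2$. Thus it does not depend on $t'$, and it vanishes for $|\xi|<60\mu$.
For $\mu|\tau|\le1$ we simply have $p_3=O_{S^0}(\mu^3)$. Using \eqref{comp}
once more, we obtain
\[
T(t)T(t')^*=\mu^2\,\frac{1_{|t-t'|\ge1/\mu}}{t-t'}\,
c(t,x,D)E(t)E(t')^*(1-S_{\le\mu})+r(t,t'),
\]
\[
\|r(t,t')\|_{L^2\to L^2}\lesssim\mu^3(1+\mu|\tau|)^{-2}+\mu^2 .
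\]
Truncated Hilbert transforms are uniformly bounded on $L^2(\R;L^2)$. So the
first term has norm $O(\mu^2)$ on $L^2(J\times\R^3)$. The same holds for $r$
by Schur's test. This proves \eqref{two}. In the flat case the errors
$O(|\tau|+\mu^{-1})$ are absent, and with them the last term in the bound for
$r$. No restriction on $J$ or $\mu$ is then needed.

\emph{Step 2: many waves.} Suppose first that $\phi$ has $n$ pieces, with
$\|f_j\|_{L^2}\le1$. Let $Bf=\phi\cdot ME(t)f$. The kernel of $BB^*$ is
$\phi(t,x)K_1\overline{\phi(t',y)}$. By \eqref{two}, its part on
$\bigcup_jI_j\times I_j$ has norm $O(\mu^2)$.

For fixed $t,t'$, the kernel defines an operator on $L^2(\R^3)$ of norm
$O(\mu^2|t-t'|^{-1})$, by \eqref{disp}. Bisect the ordered family of intervals
repeatedly, as in the Rademacher--Menshov theorem. There are $O(\log2n)$
generations. The pairs of intervals which are separated at a given generation
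contribute $O(\mu^2)$. Indeed they lie in disjoint diagonal blocks, and in
each block Hilbert's inequality applies: the kernel $(t-t')^{-1}$ is bounded
from $L^2(t'<t_0)$ to $L^2(t>t_0)$. Hence $\|B\|^2\lesssim\mu^2\log2n$.

In general, at most $2^{4i+4}$ of the $f_j$ satisfy
$2^{-i-1}<\|f_j\|_{L^2}\le2^{-i}$. Therefore
$\|B\|^2\lesssim\mu^2\sum_{i\ge0}4^{-i}(i+1)\lesssim\mu^2$.
\end{proof}

We return to the second order equation. Write
$\|v\|_{e(J)}=\|\p v\|_{L^\infty L^2}+\|Pv\|_{L^1L^2}$, with the norms taken
over $J$.

\begin{proposition}\label{ploc}
Let $|J|\le1$, or let $P=\Box$ and $J$ be arbitrary. Then
$\|S_\mu\p v\|_{L^4}\lesssim\mu^{1/2}\|v\|_{e(J)}$. For disjoint intervals
$I_j\subset J$,
\[
\Bigl\||k_\mu*\p v|\sum_j1_{I_j}|\p w_j|\Bigr\|_{L^2}
\le C(k)\,\mu\,\|v\|_{e(J)}\Bigl(\sum_j\|w_j\|_{e(I_j)}^4\Bigr)^{1/4}.
\]
\end{proposition}

\begin{proof}
In the curved case we may assume $|J|\le\delta_0$. The standard
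diagonalization of $P$ writes each component of $\p v$ as $z_++\bar z_-$, with
\[
\|z_\pm\|_{L^\infty L^2}+\|(D_t-H)z_\pm\|_{L^1L^2}\lesssim\|v\|_{e(J)} .
\]
The same is true for each $w_j$ on $I_j$. By Duhamel's formula, all these
functions are averages of homogeneous half-waves restricted to subintervals.
So Lemma \ref{lhalf} applies to them.

Now $\hat k(D_x/\mu)S_\kappa=m(D_x/\kappa)$ with
$\|m\|_{C^N}\le C(k)(1+\kappa/\mu)^{-2}$, and
$\sum_\kappa\kappa(1+\kappa/\mu)^{-2}\lesssim\mu$. In the curved case the
frequencies below $\mu_0$ remain. For them the $L^4$ bound is Bernstein's
inequality, and their contribution to $k_\mu*\p v$ has $L^2L^\infty$ norm at
most $C(k)\min(1,\mu^{3/2})\|v\|_{e(J)}$.
\end{proof}

\subsection{Analysis near infinity}

We use the flat localized energy estimate; see \cite{MeSo} or
\cite[Section 2.1]{MT}, with no obstacle. If $\Box w$ is supported in
$I\times B_\rho$ and $I$ starts at $t_0$, then
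\begin{multline}\label{mor}
\|\p w\|_{L^\infty L^2}+\sup_{r\ge1}\Bigl(r^{-1/2}\|\p w\|_{L^2(I\times B_r)}
+r^{-3/2}\|w\|_{L^2(I\times B_r)}\Bigr)\\
\lesssim_\rho\|\p w(t_0)\|_{L^2}+\|\Box w\|_{L^2}.
\end{multline}
The \emph{profile} of $w$ is $(w,\p_tw)(t)$ pulled back to time zero by the
free flow. Apply \eqref{mor} with zero data on $[t_1,t_2]$. This shows that
the increment of the profile over that interval has energy norm
$\lesssim\|\Box w\|_{L^2([t_1,t_2]\times\R^3)}$. By (U1), the right side of
\eqref{mor} therefore bounds the $U^4$ norm of the profile. If $I$ is
unbounded, the profile also has a limit.

\begin{proposition}\label{pfar}
Let $\Box v$ be supported in $I\times B_{R+3}$, with
$\|\p v(t_0)\|_{L^2}+\|\Box v\|_{L^2}\le1$. Let $k$ be smooth and supported in
$B_r$, $r\ge1$. Let $\Phi=\sum1_{I_j}\p w_j$, where the $I_j\subset I$ are
disjoint, $\Box w_j=0$, and $\sum\|\p w_j\|_{L^\infty L^2}^4\le1$. Then
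\[
\||k_\mu*\p v||\Phi|\|_{L^2}\le C(k)\,r^{1/2}\mu .
\]
\end{proposition}

\begin{proof}
Proposition \ref{ploc} handles the free wave with the data of $v$. What
remains is $\sum_nv_n$, where $v_n$ is the forward solution of
$\Box v_n=F_n:=1_{[n,n+1)}\Box v$. Since $F_n$ has compact support,
\[
\|S_\kappa k_\mu*F_n\|_{L^1L^2}\le
C(k)(1+\kappa/\mu)^{-3}\min(1,\kappa^{3/2})\|F_n\|_{L^2}.
\]
We apply Proposition \ref{ploc} at frequency $\kappa$ to $S_\kappa k_\mu*v_n$
and sum in $\kappa$. This gives
\[
\||k_\mu*\p v_n||\Phi|\|_{L^2}\le C(k)\,\mu\min(1,\mu^{3/2})\|F_n\|_{L^2}.
\]
By Huygens' principle, $k_\mu*\p v_n$ is supported where
$|t-n-|x||\le R+4+r/\mu$. These sets overlap $O(1+r/\mu)$ times. As in
\cite{SmSo}, we may therefore add the squares. Since
$(1+r/\mu)\min(1,\mu^3)\lesssim r$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{tbil}}

Let $\|v\|_{LE(I)}=1$, and let $\sum1_{I_j}\p w_j$ be a $4$-atom with
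$I_j\subset I$. We may assume that $k$ is supported in $B_r$, $r\ge1$,
provided that our constants grow polynomially in $r$. A general $k$ is then
handled by a dyadic partition of unity.

Choose a cutoff $\zeta$ which equals $1$ near $B_R$ and is supported in
$B_{R+1}$. Choose $\zeta'$ equal to $1$ on $B_{R+2}$ and supported in
$B_{R+3}$. Put $v^\infty=(1-\zeta')v$. Then $\Box v^\infty=-[\Box,\zeta']v$ is
supported in $B_{R+3}$ and is bounded in $L^2$. There are three interactions.

(i) \emph{$\zeta'v$ against $w_j$.} Partition $I$ into intervals $J$ of length
between $\frac12$ and $1$, or take $J=I$ if $I$ is shorter. The energy
inequality gives $\sum_J\|\zeta'v\|_{e(J)}^2\lesssim1$. Also
$\|w_j\|_{e(I_j\cap J)}\le\|w_j\|_{LE(I_j)}$. We apply Proposition \ref{ploc}
on each $J$ and add the squares.

(ii) \emph{$v^\infty$ against $\zeta w_j$.} If $r<\mu$, then
$k_\mu*\p v^\infty$ vanishes on $B_{R+1}$. Otherwise \eqref{mor} gives
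\[
\|k_\mu*\p v^\infty\|_{L^2L^\infty(B_{R+1})}
\lesssim\mu^{3/2}\|k\|_{L^2}\|\p v^\infty\|_{L^2(I\times B_{Cr/\mu})}
\lesssim r^{1/2}\mu\|k\|_{L^2}.
\]
We pair this with $\|\p(\zeta w_j)\|_{L^\infty L^2}\lesssim1$.

(iii) \emph{$v^\infty$ against $(1-\zeta)w_j$.} By the remark after
\eqref{mor}, the profile of $(1-\zeta)w_j$ has $U^4$ norm
$\lesssim\|w_j\|_{LE(I_j)}$. By (U3), it suffices to consider atoms made of
free waves. This is Proposition \ref{pfar}.

This proves \eqref{bil}. For \eqref{L4}, we treat $\zeta'v$ as in (i), using
$\ell^2\subset\ell^4$. The profile of $v^\infty$ is bounded in $U^4$, so the
flat $L^4$ estimate applies to it. \qed

\medskip

The same splitting shows that every $v\in LE([t_0,\infty))$ approaches a free
wave in energy. Indeed, the profile of $v^\infty$ converges. The energies of
$\zeta'v$ on the intervals $J$ are summable, so they tend to zero.

\section{Global regularity and scattering}

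We work on $I=[0,T]$ or $I=[0,\infty)$, with constants independent of $I$.
Functions on $I$ are extended by zero. Fix a large integer $\ell$, and set
\[
\omega_\la(x)=\la^3(1+\la|x|)^{-2\ell},\qquad
[z]_\la=(\omega_\la*|z|^2)^{1/2}.
\]
Let $\cW_\la$ be the set of weights $W\ge0$ such that
\[
\|W\|_K\le1,\qquad W\le\la^{1/2},\qquad
W(t,x)\le(1+\la|x-y|)^\ell\,W(t,y).
\]
These sets increase with $\la$. If $W\in\cW_\la$ and $k$ is a Schwartz
function, convolution with $k_\la$ is bounded on $L^2(W^2dx)$. For solutions
we use
\begin{align*}
\|z\|_{Z_\la}&=\|z\|_{L^\infty L^2}+\la^{-1/2}\|z\|_{L^4}
+\la^{-1}\|[z]_\la\|_K,\\
\|z\|_{X_\la}&=\|z\|_{Z_\la}+\sup_{W\in\cW_\la}\|Wz\|_{L^2}.
\end{align*}
Both norms are stable under convolution with $k_\la$, since
$\omega_\la*\omega_\la\lesssim\omega_\la$. By \eqref{Kprop} and H\"older's
inequality,
\begin{equation}\label{easy}
\|z\|_{Z_\la}\lesssim\|z\|_{L^\infty L^2}+\la^{-1}\|z\|_{L^2L^\infty}.
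\end{equation}
For forcing terms we use
\[
\|f\|_{Y_\la}=\inf\bigl(\|f_1\|_{L^2}+\la^{1/2}\|f_2\|_{L^{4/3}}\bigr)
+\la^{-1/2}\|S_\la f\|_{L^2}+\la^{-1}\|S_\la f\|_{L^\infty L^2}.
\]
The infimum is over all representations $S_\la f=S_\la(Wf_1+f_2)$ with
$W\in\cW_\la$. Finally,
\[
\|\psi\|_{X^s}^2=\sum_\la\la^{2s}\|S_\la\psi\|_{X_\la}^2,\qquad
\|f\|_{Y^s}^2=\sum_\la\la^{2s}\|f\|_{Y_\la}^2 .
\]
By Sobolev embedding and Littlewood--Paley theory, $X^{1/2}$ controls
$L^\infty\dot H^{1/2}$, $L^\infty L^3$ and $L^4$. We shall repeatedly use
Schur's test in the form
\begin{equation}\label{schur}
\sum_\mu\mu^{2s}\Bigl(\sum_\la\min(1,\la/\mu)\,d_\la\Bigr)^2
\lesssim\sum_\la\la^{2s}d_\la^2,\qquad 0<s<1 .
\end{equation}

Let $e$ be a matrix whose columns form an orthonormal frame of $u^*T\cN$. Put
$\psi_\alpha=e^T\p_\alpha u$ and $A_\alpha=e^T\p_\alpha e$. Then
$e^T\p_\alpha\p_\beta u=\p_\alpha\psi_\beta+A_\alpha\psi_\beta$. So for a wave
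map
\begin{equation}\label{dc}
a^{\alpha\beta}\p_\alpha\psi_\beta+b^\alpha\psi_\alpha
=a^{\alpha\beta}f_{\alpha\beta},\qquad
\p_\alpha\psi_\beta-\p_\beta\psi_\alpha=f_{\alpha\beta}-f_{\beta\alpha},
\end{equation}
with $f_{\alpha\beta}=-A_\alpha\psi_\beta$.

Theorem \ref{tmain} rests on two propositions. In both, ``compactly
supported'' refers to the variable $x$, locally uniformly in time. The first
is a linear estimate for \eqref{dc}.

\begin{proposition}\label{plin}
Let $g$ be as in Theorem \ref{tmain}, and let $0<s<1$. If $\psi$ and $f$ are
smooth, compactly supported, and satisfy \eqref{dc}, then
\[
\|\psi\|_{X^s}\lesssim\|\psi(0)\|_{\dot H^s}+\|f\|_{Y^s}.
\]
If $I=[0,\infty)$ and the right side is finite, then
$\psi(t)-\p v_+(t)\to0$ in $\dot H^s$ for some free wave $v_+$.
\end{proposition}

The second provides a frame in which $A\psi$ is perturbative. It does not use
the equation.

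\begin{proposition}\label{pframe}
Let $u:I\times\R^3\to\cN$ be smooth, with $u-q$ compactly supported and
$\|\p u\|_{L^\infty L^3}\le\e$. If $\e$ is small enough, there is a smooth
orthonormal frame $e$, with $e(t)$ determined by $u(t)$, such that for $0<s<1$
\begin{equation}\label{equiv}
\|\psi(t)\|_{\dot H^s}\approx\|\p u(t)\|_{\dot H^s}.
\end{equation}
If in addition $\|\psi\|_{X^{1/2}}\le\e$, then
\begin{equation}\label{cubic}
\|A_\alpha\psi_\beta\|_{Y^s}\lesssim\e^2\|\psi\|_{X^s}.
\end{equation}
\end{proposition}

We first show how the main results follow, and prove the propositions
afterwards.

\begin{proof}[Proof of Theorem \ref{tmain}]
By the classical local theory \cite{ShStBook}, there is a unique smooth
solution on a maximal interval $[0,T_*)$. The function $u-q$ is compactly
supported, and if $T_*<\infty$ then $\p u$ is unbounded.

Fix a small $\e$, and take $\e_0\ll\e$. Suppose that
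\[
\|\p u\|_{L^\infty L^3}+\|\psi\|_{X^{1/2}}\le\e\quad\text{on }[0,T].
\]
The two propositions give
$\|\psi\|_{X^s}\lesssim\|\p u(0)\|_{\dot H^s}+\e^2\|\psi\|_{X^s}$. These norms
are finite because $\psi$ is smooth and compactly supported. Hence
\begin{equation}\label{apriori}
\|\psi\|_{X^s}\lesssim\|\p u(0)\|_{\dot H^s},\qquad s=\tfrac12,\ \tfrac78 .
\end{equation}
Since $|\psi|=|\p u|$, this improves the assumed bound to $O(\e_0)$. The norms
are continuous in $T$, by \eqref{Kprop}, the bound $W\le\la^{1/2}$, and
dominated convergence. At $T=0$ they are $O(\e_0)$, by \eqref{equiv}. So
\eqref{apriori} holds for all $T<T_*$. By Bernstein's inequality,
\[
\|\psi\|_{L^4L^6}\lesssim\sum_\la\la^{3/4}\|S_\la\psi\|_{X_\la}
\lesssim\|\p u(0)\|_{\dot H^{1/2}}+\|\p u(0)\|_{\dot H^{7/8}} .
\]

To pass to higher regularity we use covariant energy estimates, as in
\cite{ShSt}. Let $\mathbf D=\p+A$. The commutator
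$[\mathbf D_\alpha,\mathbf D_\beta]$ is the curvature tensor of $\cN$
evaluated on $\psi_\alpha,\psi_\beta$. Differentiating \eqref{dc} gives
\begin{align*}
|a^{\alpha\beta}\mathbf D_\alpha\mathbf D_\beta\psi|
&\lesssim|\mathbf D\psi|+|\psi|+|\psi|^3,\\
|a^{\alpha\beta}\mathbf D_\alpha\mathbf D_\beta\mathbf D\psi|
&\lesssim|\mathbf D^2\psi|+(1+|\psi|^2)|\mathbf D\psi|+|\psi|+|\psi|^4 .
\end{align*}
In the energy identity for a section $z$, the curvature contributes
$O(|\psi|^2|z||\mathbf Dz|)$. Put
$\mathcal E(t)=\sum_{j\le2}\|\mathbf D^j\psi(t)\|_{L^2}$. Since
$|\nabla|z||\le|\mathbf Dz|$, Sobolev embedding gives
\[
\|\psi\|_{L^6}+\|\mathbf D\psi\|_{L^6}+\|\psi\|_{L^\infty}\lesssim\mathcal E .
\]
Therefore
\[
\mathcal E(t)\lesssim\mathcal E(0)
+\int_0^t\bigl(1+\|\psi(t')\|_{L^6}^3\bigr)\mathcal E(t')\,dt' .
\]
If $T_*$ were finite, Gronwall's inequality would bound $\mathcal E$, and
hence $\p u$, on $[0,T_*)$. So $T_*=\infty$.

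By monotone convergence, \eqref{apriori} holds on $[0,\infty)$. Together with
\eqref{equiv} this gives \eqref{mainbd}. Scattering follows from \eqref{cubic}
and the last statement of Proposition \ref{plin}.
\end{proof}

In the next two proofs, $\zeta_0$ is a cutoff which equals $1$ on $B_{R_0+1}$
and is supported in $B_{R_0+2}$.

\begin{proof}[Proof of Corollary \ref{cor}]
We verify \eqref{led}. For $g=-dt^2+\gamma$, homogeneous solutions with data
supported in $B_\rho$ satisfy
\[
\|(v,\p v)(t)\|_{L^2(B_\rho)}\lesssim_\rho e^{-ct}\|\p v(0)\|_{L^2};
\]
see \cite{Va} and the discussion in \cite{SmSo}. We apply this to $\p_tv$ and
use elliptic regularity, which gives the same bound with $H^1$ in place of
$L^2$. By the energy inequality and finite speed of propagation, both bounds
persist, from any initial time, if $g$ is changed on a bounded time interval.

Given $v$ as in \eqref{led}, let $v^0$ be the free wave with the same data.
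Then $v-(1-\zeta_0)v^0$ has compactly supported data and forcing. By
\eqref{mor}, these are bounded in $H^{j+1}\times H^j$ and $L^2H^j$ by the
right side of \eqref{led}. Duhamel's formula and Young's inequality now bound
the second term in \eqref{led}.

For the first term we use the energy identity for $v$ and $\nabla v$. For
large $t$, it contains only $\int Pv\,\p_tv$ and
$\int P\nabla v\cdot\p_t\nabla v$. These integrals are taken over $B_\rho$ and
are controlled by what we have just proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plin}]
Let $\cA^p$ be the atomic space generated by the $p$-atoms. It has the
property (U3), and $\cA^2\subset\cA^4$.

\emph{Step 1: consequences of Theorem \ref{tbil}.} Translating $k$ by $\mu y$
increases $C(k)$ at most by a fixed power of $1+\mu|y|$. We square \eqref{bil}
and integrate against $\omega_\mu(y)$. If $\ell$ is large, this bounds
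$\|[S_\mu\p v]_\mu\|_K$ by $C\mu\|v\|_{LE}$. With \eqref{Kprop} and
\eqref{L4}, we get
\begin{equation}\label{AX}
\|S_\mu\Phi\|_{X_\mu}\lesssim\|\Phi\|_{\cA^2},\qquad
\|S_\mu\Phi\|_{L^4}\lesssim\mu^{1/2}\|\Phi\|_{\cA^4}.
\end{equation}

Call a function \emph{admissible} if it is a finite sum of terms
$c(t,x)\,m(D_x/\la)S_\la f$, where $|c|\lesssim1$, $|\nabla c|\lesssim\la$,
and $m$ lies in a bounded subset of $C_0^\infty$. For such a function $F$,
\begin{equation}\label{pair}
\Bigl|\int F\,\Phi\,dx\,dt\Bigr|\lesssim\|f\|_{Y_\la}\|\Phi\|_{\cA^4}.
\end{equation}
Indeed, each term has the form $\int(Wf_1+f_2)\,k_\la*(c\Phi)$, with $\hat k$
compactly supported. If $\|\Phi\|_{\cA^4}\le1$, then
\[
\|Wk_\la*(c\Phi)\|_{L^2}\lesssim\|W\Phi\|_{L^2}\le1,
\]
\[
\|k_\la*(c\Phi)\|_{L^4}\lesssim
\sum_\kappa\min(1,\la/\kappa)\|S_\kappa\Phi\|_{L^4}\lesssim\la^{1/2}.
\]
In the last line we used that, for $\kappa\gg\la$, only the part of $c$ at
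frequency $\approx\kappa$ contributes.

\emph{Step 2: reduction to a wave equation.} Put
$G_{\alpha\beta}=f_{\alpha\beta}-f_{\beta\alpha}$ and
\[
v=\Delta^{-1}\p_j\psi_j,\qquad\chi_\alpha=\Delta^{-1}\p_jG_{j\alpha}.
\]
Then $\psi_\alpha=\p_\alpha v+\chi_\alpha$. Write $Pw=0$ as a system
$\p_t(w,w_t)=L(t)(w,w_t)$. By \eqref{dc}, $V=(v,\psi_0)$ solves
\begin{equation}\label{sys}
\p_tV=LV+\Gamma f,\quad
\Gamma f=\bigl(-\chi_0,\ a^{ij}\p_i\chi_j+b^j\chi_j+a^{0j}G_{0j}
-a^{\alpha\beta}f_{\alpha\beta}\bigr).
\end{equation}
For a pair $V=(V_1,V_2)$ we write $V^\sharp=(V_2,\nabla V_1)$. Thus
$\psi=V^\sharp+(0,\chi_1,\chi_2,\chi_3)$. By \eqref{easy}, Bernstein's
inequality and $W\le\la^{1/2}$,
\[
\|S_\la\chi\|_{X_\la}\lesssim\|S_\la\chi\|_{L^\infty L^2}
+\la^{1/2}\|S_\la\chi\|_{L^2}\lesssim\|f\|_{Y_\la}.
\]

By Hardy's inequality, $\Gamma$ maps $L^2$ to $\dot H^1\times L^2$. So
$V=\sum_\la V^\la$, where $V^\la$ has data $S_\la V(0)$ and forcing
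$\Gamma^\la=\Gamma S_\la f$. We shall prove
\begin{equation}\label{goal}
\|(V^\la)^\sharp\|_{\cA^2}+\la^{-1}\|\nabla(V^\la)^\sharp\|_{\cA^2}
\lesssim d_\la:=\|S_\la\psi(0)\|_{L^2}+\|f\|_{Y_\la}.
\end{equation}
By \eqref{AX}, this yields
$\|S_\mu(V^\la)^\sharp\|_{X_\mu}\lesssim\min(1,\la/\mu)d_\la$. The estimate in
the proposition then follows from \eqref{schur}.

Suppose that $F$ is supported in $B_R$ and that
\begin{equation}\label{err}
\|F\|_{L^2}+\la^{-1}\|F\|_{L^2H^1}\lesssim d_\la .
\end{equation}
By \eqref{led}, the forward solution of $Pw=F$ satisfies
$\|w\|_{LE}+\la^{-1}\|\nabla w\|_{LE}\lesssim d_\la$. Here we use that
$[P,\nabla]$ contains no $\p_t^2$. When $\la>1$, the same bound holds for the
homogeneous solution with data $S_\la V(0)$. So it suffices to build an
approximate solution which obeys \eqref{goal} and has an error $(0,F)$ as in
\eqref{err}. For $\la>1$ its data may be taken to be zero. The construction
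follows the parametrix of \cite[Section 3]{MT}.

\emph{Step 3: $\la>1$, forcing far from the perturbation.} Let $\zeta_1=1$ on
$B_{R_0+2}$, with support in $B_{R_0+3}$. For $\theta=\zeta_1$ or $1-\zeta_1$,
both $(\theta\Gamma^\la)^\sharp$ and
$\la^{-1}\nabla(\theta\Gamma^\la)^\sharp$ are admissible.

Let $V^\infty$ solve the flat system with zero data and forcing
$(1-\zeta_1)\Gamma^\la$. If $w$ is a free wave, then by \eqref{mor} its energy
bounds the $LE$ norms of $(1-\zeta_0)w$ and $(\nabla\zeta_0)w$. Moreover
$w=(1-\zeta_0)w$ on the support of the forcing. Hence (U2) and \eqref{pair}
bound the profiles of $V^\infty$ and $\la^{-1}\nabla V^\infty$ in $U^2$ by
$Cd_\la$.

It follows that $(1-\zeta_0)V^\infty$ obeys \eqref{goal}. It solves the curved
system with forcing $(1-\zeta_1)\Gamma^\la+(0,[\Delta,\zeta_0]V_1^\infty)$.
The error satisfies \eqref{err}, because the homogeneous estimate \eqref{mor}
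extends to $U^2$ atoms.

\emph{Step 4: $\la>1$, forcing near the perturbation.} On $J=[n,n+1]\cap I$,
let $V^J$ solve the curved system with forcing $\zeta_1\Gamma^\la$ and zero
data at $t=n$. With respect to the energy
\[
\int|V_2-a^{0j}\p_jV_1|^2+(a^{ij}+a^{0i}a^{0j})\p_iV_1\p_jV_1\,dx,
\]
the operator $L(t)$ is skew-adjoint up to a bounded operator. So the orbits of
the adjoint flow solve the same system, up to a bounded term. By Duhamel's
formula, on $J$ they are averages of solutions of $Pw=0$ restricted to
subintervals. For such $w$ the energy bounds the $LE(J)$ norm.

By (U2), (U3) and \eqref{pair}, the pullback of $V^J$ by the curved flow
therefore has $U^2$ norm $\lesssim d_{\la,J}$. Here
\[
d_{\la,J}=\|f_1\|_{L^2(J\times\R^3)}+\la^{1/2}\|f_2\|_{L^{4/3}(J\times\R^3)},
\qquad\sum_Jd_{\la,J}^2\lesssim d_\la^2,
\]
for a fixed, nearly optimal representation of $S_\la f$. The system for
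$\nabla V^J$ has the additional forcing $(\nabla L)V^J$, whose energy norm is
$O(\|(V^J)^\sharp\|_{H^1})$. By Gronwall's inequality, $\la^{-1}\nabla V^J$
satisfies the same bound as $V^J$.

For $t\ge n+1$, let $w^J$ be the homogeneous solution with data $V^J(n+1)$.
Let $\beta(t)$ equal $1$ near $n+1$ and vanish for $t\ge n+2$. We continue
$V^J$ by $(\beta w^J,\p_t(\beta w^J))$. By the choice of $R$, the result is
supported in $[n,n+2]\times B_R$. It solves the curved system with forcing
\[
1_J\zeta_1\Gamma^\la-\bigl(0,1_{t>n+1}P(\beta w^J)\bigr).
\]
Its error obeys \eqref{err} with $d_{\la,J}$ in place of $d_\la$. By (U3) and
finite overlap, the sum over $J$ obeys \eqref{goal}, and its error obeys
\eqref{err}.

\emph{Step 5: $\la\le1$.} Let $\tilde V$ solve the flat version of
\eqref{sys}, with $S_\la f$ in place of $f$ and with data $S_\la V(0)$. Its
forcing is admissible, with constant coefficients $c$. By \eqref{mor}, free
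waves of frequency $O(1)$ belong to $LE$. Hence (U2) and \eqref{pair} bound
the profile of $\tilde V$ in $U^2$ by $Cd_\la$. As $\tilde V$ has frequency
$\approx\la$, it obeys \eqref{goal}.

In the curved system $\tilde V$ has an error $(0,F)$ supported in $B_{R_0}$,
with
\[
\|F\|_{L^2H^1}\lesssim\|\tilde V^\sharp\|_{L^2H^2(B_{R_0})}
+\la^{-1}\|S_\la f\|_{L^2L^\infty}\lesssim\la d_\la .
\]
For the first term we applied \eqref{mor}, including its undifferentiated
term, to the components of $\tilde V^\sharp$. For the second we used
Bernstein's inequality. This is \eqref{err}, so \eqref{goal} is proved.

\emph{Step 6: scattering.} On $I=[0,\infty)$ the Duhamel integrals above
converge in $U^2$, since the norms of $f_1$ and $f_2$ over $[T,\infty)$ tend
to zero. By the remark at the end of Section 2, each $2$-atom approaches the
gradient of a free wave in $L^2$. Hence so does each $(V^\la)^\sharp$. The
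bounds above make the sums over $\la$ and $\mu$ converge uniformly in time in
$\dot H^s$, so $V^\sharp$ scatters in $\dot H^s$.

Finally, $\p_t\chi_j$ is the divergence free part of $G_{0j}$. Thus
$S_\la\chi_j$ and its time derivative lie in $L^2$, and $S_\la\chi_j(t)\to0$
in $L^2$. By dominated convergence, $\chi_j(t)\to0$ in $\dot H^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pframe}]
We use a version of Tao's caloric gauge \cite{TaoCal} in which the harmonic
map heat flow is replaced by linear smoothing. For related constructions see
\cite{Tat05,StTa}.

\emph{Step 1: the frame.} For $\sigma>0$ let $u_\sigma=S_{\le\sigma}u$. At
each time,
\[
\|u-u_\sigma\|_{L^3}\lesssim\e\sigma^{-1},\qquad
\|\nabla u_\sigma\|_{L^\infty}\lesssim\e\sigma .
\]
Averaging over balls of radius $1/\sigma$, as in \cite{SU}, gives
$\operatorname{dist}(u_\sigma,\cN)\lesssim\e$. Let $\pi_\sigma$ be the
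orthogonal projection onto the tangent space at the point of $\cN$ nearest to
$u_\sigma$. It is a smooth function of $u_\sigma$.

As $\sigma\to0$ we have $u_\sigma\to q$. Starting from a fixed orthonormal
basis of $T_q\cN$, we define $e_\sigma$ by parallel transport:
\[
\p_\sigma e_\sigma=(\p_\sigma\pi_\sigma)e_\sigma .
\]
All derivatives of $\p_\sigma u_\sigma$ are integrable in $\sigma$ in the
uniform norm, locally in time. So $e=\lim_{\sigma\to\infty}e_\sigma$ is a
smooth orthonormal frame of $u^*T\cN$.

Put $A^\sigma_\alpha=e_\sigma^T\p_\alpha e_\sigma$. Since
$e_\sigma=\pi_\sigma e_\sigma$ and $\p_\sigma e_\sigma$ is normal,
\begin{equation}\label{de}
\p_\alpha e_\sigma=e_\sigma A_\alpha^\sigma+(\p_\alpha\pi_\sigma)e_\sigma,
\qquad
\p_\sigma A^\sigma_\alpha
=e_\sigma^T[\p_\sigma\pi_\sigma,\p_\alpha\pi_\sigma]e_\sigma .
\end{equation}
Let $y_\sigma=S_{\le\sigma}\p u$ and $z_\sigma=\sigma^2\p_\sigma u_\sigma$.
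The latter is a multiplier of order zero, supported in
$\sigma\le|\xi|\le2\sigma$, applied to $\nabla u$. By \eqref{de},
\begin{equation}\label{Aint}
A^{\sigma_0}=\int_0^{\sigma_0}\Omega^\sigma\,\frac{d\sigma}{\sigma},\qquad
\Omega^\sigma=\sigma^{-1}\mathcal Q(e_\sigma,u_\sigma)(z_\sigma,y_\sigma),
\end{equation}
where $\mathcal Q$ is a bilinear form with smooth coefficients.

We have $|y_\sigma|+|z_\sigma|\lesssim\min(\e\sigma,\mathcal M\p u)$, where
$\mathcal M$ is the Hardy--Littlewood maximal operator in $x$. Inserting this
into \eqref{Aint}, as in Hedberg's inequality, gives
$|A^\sigma|\lesssim\e^2\sigma$ and $|A|\lesssim\e\,\mathcal M\p u$. By
\eqref{de} it follows that, at each time,
\begin{equation}\label{grade}
\|\nabla e\|_{L^p}\lesssim\|\p u\|_{L^p},\qquad p=3,4 .
\end{equation}
Induction in \eqref{de} and \eqref{Aint} also gives
$|\nabla^je_\sigma|\lesssim\sigma^j$ for each $j$.

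\emph{Step 2: from $\psi$ to $\p u$.} We have $\p u=e\psi$. If $\kappa\ll\la$
or $\kappa\gg\la$, only the part $\tilde e$ of $e$ at frequency
$\approx\max(\kappa,\la)$ contributes to $S_\la(eS_\kappa\psi)$. At each time,
$\|S_\la(eS_\kappa\psi)\|_{L^2}$ is then bounded by a constant times
\[
\|\tilde e\|_{L^3}\|S_\kappa\psi\|_{L^6}\quad(\kappa\ll\la),\qquad
\la\|\tilde e\|_{L^3}\|S_\kappa\psi\|_{L^2}\quad(\kappa\gg\la).
\]
By \eqref{grade} and Bernstein's inequality, for all $\kappa$ and $\la$,
\[
\|S_\la(eS_\kappa\psi)\|_{L^2}
\lesssim\min(\kappa/\la,\la/\kappa)\|S_\kappa\psi\|_{L^2}.
\]
The same bound holds for multiplication by $e^T$. This proves \eqref{equiv}.

Now assume that $\|\psi\|_{X^{1/2}}\le\e$. Then $\|\p u\|_{L^4}\lesssim\e$,
and so $\|\tilde e\|_{L^4}\lesssim\max(\kappa,\la)^{-1}$. Bernstein's
inequality gives
\[
\la^{-1}\|S_\la(eS_\kappa\psi)\|_{L^2L^\infty}\lesssim
\kappa^{-1/2}\|S_\kappa\psi\|_{L^4}\cdot
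\begin{cases}(\kappa/\la)^{5/4},&\kappa\ll\la,\\
(\la/\kappa)^{1/2},&\kappa\gg\la.\end{cases}
\]
For $\kappa\approx\la$ we use instead the pointwise bound
$[S_\la(eS_\kappa\psi)]_\la\lesssim[S_\kappa\psi]_\kappa$. Put
$n_\la=\|S_\la\p u\|_{Z_\la}$. By \eqref{easy} and \eqref{schur},
\begin{equation}\label{transfer}
\sum_\la\la^{2s}n_\la^2\lesssim\|\psi\|_{X^s}^2,\qquad0<s<1 .
\end{equation}

\emph{Step 3: the decomposition.} Fix $\la$. Put $\sigma_0=\la/16$ and
$\tilde\psi=\sum_{\la/4\le\kappa\le4\la}S_\kappa\psi$. Let
$A'=A-A^{\sigma_0}$ and $A''=(1-S_{\le\sigma_0})A$. Considering frequency
supports, we find
\[
S_\la(A\psi)=S_\la(A^{\sigma_0}\tilde\psi+f_2),\qquad
f_2=(A'-A'')\tilde\psi+A''\psi .
\]

For the first term, the solution itself supplies the weight. Define
\[
W^2=(C\e)^{-2}\sum_{\mu\le\la/4}\mu^{-1}[S_\mu\p u]_\mu^2 .
\]
If $C$ is large, then $W\in\cW_{\la/4}$. This follows from \eqref{Kprop}, from
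\eqref{transfer} with $s=\frac12$, and from $[S_\mu\p u]_\mu\lesssim\e\mu$. By
\eqref{Aint} and Schur's test,
\[
|A^{\sigma_0}|\lesssim\sum_{\substack{\mu,\nu\le\la/4\\ \mu\lesssim\nu}}
\nu^{-1}[S_\mu\p u]_\mu[S_\nu\p u]_\nu\lesssim\e^2W^2 .
\]
So $A^{\sigma_0}\tilde\psi=Wf_1$ with $|f_1|\lesssim\e^2W|\tilde\psi|$. Using
$W\le\la^{1/2}$ for the last two terms of the $Y_\la$ norm, we obtain
\begin{equation}\label{lowhigh}
\|A^{\sigma_0}\tilde\psi\|_{Y_\la}\lesssim
\e^2\sum_{\la/4\le\kappa\le4\la}\|S_\kappa\psi\|_{X_\kappa}.
\end{equation}

\emph{Step 4: the remainder.} We estimate $z_\sigma y_\sigma$ in
$L^4\cdot L^4$ and in $L^\infty L^2\cdot L^\infty$. Together with
$|\nabla^je_\sigma|\lesssim\sigma^j$ and Bernstein's inequality, this gives
\[
\sigma^{1/2}\|\nabla^j\Omega^\sigma\|_{L^2}
+\|\nabla^j\Omega^\sigma\|_{L^\infty L^2}
\lesssim\e\sigma^j\sum_{\nu\approx\sigma}n_\nu,\qquad j\le2 .
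\]
We use $j=0$ for $\sigma\ge\sigma_0$. For the part of $A''$ with
$\sigma<\sigma_0$ we use $j=2$. With
$\tilde n_\la=\sum_\nu\min(1,\nu/\la)n_\nu$, the result is
\[
\la^{1/2}\|(A',A'')\|_{L^2}+\|(A',A'')\|_{L^\infty L^2}
\lesssim\e\,\tilde n_\la .
\]
Both $\psi$ and $\tilde\psi$ are $O(\e)$ in $L^4\cap L^\infty L^3$. Hence
\[
\la^{1/2}\|f_2\|_{L^{4/3}}+\|f_2\|_{L^\infty L^{6/5}}
\lesssim\e^2\tilde n_\la .
\]
By Bernstein's inequality,
\[
\|S_\la f_2\|_{L^{4/3}L^2}\lesssim\la^{1/4}\e^2\tilde n_\la,\qquad
\|S_\la f_2\|_{L^\infty L^2}\lesssim\la\e^2\tilde n_\la .
\]
Interpolation gives $\|S_\la f_2\|_{L^2}\lesssim\la^{1/2}\e^2\tilde n_\la$.
Thus $\|f_2\|_{Y_\la}\lesssim\e^2\tilde n_\la$. Combining this with
\eqref{lowhigh}, \eqref{schur} and \eqref{transfer} proves \eqref{cubic}.
\end{proof}

\end{document}
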